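# Epstein zeta functions without positive real zeros in every large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every sufficiently large dimension there is a lattice whose Epstein zeta function has no zero on $(0,\infty)$. This answers a question of Sarnak and Strömbergsson. We also prove a central limit theorem for the Epstein zeta function of a random lattice at and near the central point, answering a question of Södergren.

## 1. Introduction

Let $X_n$ be the space of lattices of covolume one in $\mathbb R^n$, with its invariant probability measure $\mu$. The Epstein zeta function
$$E(L,s)=\sum_{x\in L\setminus0}|x|^{-2s}$$
continues meromorphically, with a single pole at $s=n/2$. The function $\pi^{-s}\Gamma(s)E(L,s)$ is invariant under $(L,s)\mapsto(L^*,n/2-s)$, where $L^*$ is the dual lattice. Since $E(L,0)=-1$, there is no zero on $(0,\infty)$ exactly when
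$$E(L,s)<0\qquad\text{for all }0<s<n/2.$$
We call such a lattice *zero-free*.

### Previous results

Sarnak and Strömbergsson [SS] observed that a lattice minimizing $E(\cdot,s)$ for every $s$ must be zero-free. They proved that $D_4$, $E_8$ and the Leech lattice are zero-free, and asked whether zero-free lattices exist in high dimensions. Terras [T] had shown that a sufficiently short vector forces a real zero.

The strongest previous results are due to Södergren [S]. For fixed $\varepsilon>0$, the probability that $E(L,s)<0$ on $[(\frac14+\varepsilon)n,\frac n2)$ has a positive limit. However, the probability of being zero-free tends to $0$. The later universality theorems of Andersson and Södergren [AS] also stay at distance $\gg n$ from the central point $n/4$.

Södergren found the limit law of $E(L,cn)$ for fixed $c\in(\frac14,\frac12)$ and asked what happens when $c=\frac14$ or $c\to\frac14$. This question is restated as outstanding in [StS1, StS2]. Put
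$$\kappa=1-\log2=0.3068\ldots$$
As explained in [StS1], the problem calls for joint control of $L$ and $L^*$ in balls of volume up to $e^{\kappa n/2}$. The central limit theorem of [StS1] covers volumes $e^{o(n)}$, and the joint limit theorem of [StS2] covers bounded volumes.

### New results

We write $|A|$ for the Hilbert–Schmidt norm and $\omega_n$ for the volume of the unit ball.

**Theorem 1.** *Zero-free lattices exist in every sufficiently large dimension. More precisely, for all $L\in X_n$ outside a set of measure $o(1)$, there is a traceless symmetric matrix $A$ with $|A|\le(\log n)^{2/3}/n$ such that $e^{A/2}L$ is zero-free.*

**Theorem 2.** *Let $\delta=\delta_n\ge0$ tend to $0$, and put $\sigma^2=2\int_0^{\kappa n}e^{-2\delta u}\,du$. For random $L\in X_n$,*
$$\sigma^{-1}\omega_n^{-1/2-\delta}\,E\Big(L,\frac n4+\frac{n\delta}2\Big)\longrightarrow N(0,1)$$
*in distribution. In particular, $E(L,n/4)/\sqrt{2(1-\log2)\,n\,\omega_n}\to N(0,1)$.*

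The functional equation transfers Theorem 2 to $\delta_n\le0$. We do not compute the dimension threshold in Theorem 1, and we make no claim about dimensions below it.

### Method

The strategy resembles that of Lagarias and Rains [LR]. They prove that a regularized Mellin transform of a theta function has no zeros on a line where it is real. To do so, they place the theta function in a continuous family $\theta^w$ that respects the functional equation, and show that the infinitesimal generator of the family is positive.

Powers $\theta^w$ are generally not theta functions of lattices; here we deform the metric. Our deformation commutes with duality, and its generator has the same sign at every point of the critical interval. In [LR], positivity comes from a Lévy–Khintchine formula. Its counterpart here is Proposition 3: through order four, lattice sums have the moments of an infinitely divisible law with one jump part from $L$ and another from $L^*$.

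Moving short vectors by a small symmetric matrix is also related to Klartag's packing construction [K]. Theorem 2 uses Meckes's principle [M] that a Laplace eigenfunction with nearly constant gradient length is nearly Gaussian.

**Conventions.** Throughout, $n$ is large, and $c>0$ denotes a constant that may change from line to line. "With high probability" (w.h.p.) means with probability $1-o(1)$. We write $\|Y\|_\mu=(\mathbb E|Y|^2)^{1/2}$. For $x\ne0$, put
$$R=\pi|x|^2,\qquad V=\omega_n|x|^n=\frac{R^{n/2}}{\Gamma(n/2+1)},\qquad u=\log V.$$
On radial functions, Lebesgue measure is $dV=e^u\,du$. Stirling's formula gives, uniformly in $x$,
$$R=(1+o(1))\frac n{2e}\,e^{2u/n}.\tag{1}$$

## 2. A self-dual fourth moment formula

All test functions are even, with values in $\mathbb R$ or in a finite-dimensional Euclidean space. For $f\in L^1(\mathbb R^n)$, put
$$S(f)=S_L(f)=\sum_{x\in L\setminus0}f(x)-\int f,\qquad S^*(f)=S_{L^*}(f).$$
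The map $L\mapsto L^*$ preserves $\mu$. Siegel's mean value formula gives $\mathbb E|S(f)|\le2\|f\|_1$. With $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, Poisson summation gives $S^*(f)=S(\hat f)$ for Schwartz $f$.

We use two classical results.

**Rogers' formula** ([R]; this form is [StS2, Theorem 1.5 and §2]). For $k<n$ and Schwartz functions $f_1,\dots,f_k$,
$$\mathbb E\prod_{i=1}^k\sum_{x\in L}f_i(x)=\sum_WI_W,\qquad I_W=\int_{(\mathbb R^n)^m}\prod_{i=1}^kf_i\Big(\sum_{r=1}^mw_{ri}y_r\Big)\,dy.$$
The sum runs over all subspaces $W\subset\mathbb Q^k$ and converges absolutely. Here $m=\dim W$, and the rows of $(w_{ri})$ form a basis of $W\cap\mathbb Z^k$. For $W=0$ the term is $\prod f_i(0)$.

**The sharp Hausdorff–Young inequality** [B]. For $1<p\le2$ and $1/p+1/q=1$,
$$\|\hat f\|_q\le(p^{1/p}q^{-1/q})^{n/2}\|f\|_p.\quad\text{In particular, }\ \|\hat f\|_4\le e^{-n/16}\|f\|_{4/3}.\tag{2}$$

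Put $N(f)=\|f\|_2+\|f\|_4+\|\hat f\|_4$, so that $N(\hat f)=N(f)$.

**Proposition 3.** *For real even Schwartz functions,*
$$\mathbb E\,S(f_1)S(f_2)=2\langle f_1,f_2\rangle+O(2^{-n/2}\|f_1\|_2\|f_2\|_2),\tag{3}$$
$$\mathbb E\prod_{i=1}^4S(f_i)=4\sum_{\{ij\},\{kl\}}\langle f_i,f_j\rangle\langle f_k,f_l\rangle+8\int\prod f_i+8\int\prod\hat f_i+O\Big(e^{-n/16}\prod N(f_i)\Big),\tag{4}$$
*where the sum is over the three pairings of $\{1,2,3,4\}$.*

*Proof.* Call $W$ *admissible* if no coordinate vanishes identically on $W$ and no standard basis vector lies in $W$. A vanishing coordinate $i$ splits off a factor $f_i(0)$ from $I_W$, and a basis vector $e_i\in W$ splits off a factor $\hat f_i(0)$. Since $\sum_{x\in L}f(x)=S(f)+f(0)+\hat f(0)$, induction on $k$ gives
$$\mathbb E\prod_{i=1}^kS(f_i)=\sum_{W\text{ admissible}}I_W.$$

For $k=2$, the admissible subspaces are the lines through primitive vectors $(a_1,a_2)$ with $a_1a_2\ne0$. Cauchy–Schwarz gives $|I_W|\le|a_1a_2|^{-n/2}\|f_1\|_2\|f_2\|_2$. The two lines with $|a_1a_2|=1$ give the main term in (3), and the others give the error term.

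Now let $k=4$.

*Dimension one.* The subspace is spanned by a primitive vector $a$ with all $a_i\ne0$. Hölder's inequality gives $|I_W|\le\prod|a_i|^{-n/4}\|f_i\|_4$. The eight lines with all $|a_i|=1$ contribute $8\int\prod f_i$. The others contribute $O(2^{-n/4}\prod\|f_i\|_4)$.

*Dimension three.* Here $W=a^\perp$ with $a$ as above, and Fourier inversion gives $I_W=\int\prod\hat f_i(a_i\xi)\,d\xi$. The total is therefore $8\int\prod\hat f_i+O(2^{-n/4}\prod\|\hat f_i\|_4)$.

*Dimension two.* The four columns of $(w_{ri})$ are nonzero, and no three are parallel. Let $p_{ij}$ be the determinant of columns $i,j$. These six integers determine $W$, and the pairs with $p_{ij}=0$ are disjoint. There are three cases.

(i) Two determinants vanish, say $p_{12}=p_{34}=0$. Then $W$ is a direct sum of two admissible lines. These subspaces contribute $\mathbb E[S(f_1)S(f_2)]\,\mathbb E[S(f_3)S(f_4)]$. By (3), this case gives the pairing terms.

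(ii) No determinant vanishes. Cauchy–Schwarz gives $|I_W|\le|p_{12}p_{34}|^{-n/2}\prod\|f_i\|_2$. Taking the geometric mean over the three pairings,
$$|I_W|\le\prod_{i<j}|p_{ij}|^{-n/6}\prod_i\|f_i\|_2.$$
The relation $p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0$ shows that not all $p_{ij}$ are $\pm1$. The total is thus $O(2^{-n/6}\prod\|f_i\|_2)$.

(iii) Exactly one determinant vanishes, say $p_{12}$. After a change of basis, the columns are $(a_1,0)$, $(a_2,0)$, $(b_3,a_3)$, $(b_4,a_4)$, with all $a_i\ne0$. Put
$$\Phi(x)=f_1(a_1x)f_2(a_2x),\qquad\Psi(\xi)=\hat f_3(a_4\xi)\hat f_4(a_3\xi).$$
By Plancherel, $\int f_3(b_3x+a_3y)f_4(b_4x+a_4y)\,dy=\hat\Psi(p_{34}x)$. Hölder's inequality and (2) give
$$|I_W|\le|p_{34}|^{-n/4}\|\Phi\|_{4/3}\|\hat\Psi\|_4\le e^{-n/16}|a_1a_2a_3a_4p_{34}|^{-n/4}\prod N(f_i),$$
where we used $\|gh\|_{4/3}\le\|g\|_2\|h\|_4$ for both $\Phi$ and $\Psi$. The five nonzero integers $a_1,\dots,a_4,p_{34}$ determine every $p_{ij}$. Summing over them gives the error term in (4). ∎

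By approximation in $L^1\cap L^2$, (3) implies
$$\|S(f)\|_\mu\ll\|f\|_2\qquad(f\in L^1\cap L^2).\tag{5}$$
Summing over coordinates gives the same bound for vector-valued $f$, with the same constant.

Formulas (3) and (4) also hold for bounded, compactly supported $f_i$. Moreover, any $S(f_i)$ on the left may be replaced by $S^*(f_i)$, provided $f_i$ is replaced by $\hat f_i$ on the right. To see this, approximate each $f_i$ by Schwartz functions in $L^1\cap L^4$, and hence in the norm $N$. By (4), the lattice sums converge in $L^4(\mu)$, and Siegel's formula identifies their limits.

We record two consequences of (2) and Hölder's inequality. If $f$ is supported in $V\le e^{n/5}$, then
$$\|\hat f\|_4\le e^{-n/16+n/20}\|f\|_2=e^{-n/80}\|f\|_2.\tag{6}$$
If $f,g$ are supported in $V\le e^{\alpha_1n}$ and $V\le e^{\alpha_2n}$, with fixed $\alpha_1+\alpha_2<\kappa$, then
$$|\langle f,\hat g\rangle|\le e^{-cn}\|f\|_2\|g\|_2.\tag{7}$$
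Indeed, take $1/p=1/2+t$. The constant in (2) is $\exp(n(-\kappa t+O(t^2)))$, while passing from the two $L^p$ norms to $L^2$ norms costs $e^{(\alpha_1+\alpha_2)tn}$. A small fixed $t>0$ gives (7).

### Correlations of derivatives

Let $P=P_x=xx^{\mathsf T}/|x|^2$ and $P^\circ=P-I/n$, regarded as vectors in the Euclidean space of symmetric matrices. For radial $h$, put
$$T_j(h)=S(hP^{\otimes j}),\qquad D(h)=S(hP^\circ)=\sum_{x\in L\setminus0}h(x)P_x^\circ,\qquad D^*(h)=S^*(hP^\circ).$$
Write $T\cdot M$ for the contraction of a tensor $T$ with a matrix $M$ in the first slot. For traceless $M$, we have $T_1(h)\cdot M=\langle D(h),M\rangle$.

**Lemma 4.** *Fix $\alpha_1,\alpha_2\in(0,\frac15]$ with $\alpha_1+\alpha_2<\kappa$. Let $h,\varphi$ be bounded radial functions supported in $V\le e^{\alpha_1n}$ and $V\le e^{\alpha_2n}$ respectively. Put*
$$\eta=n^{-1/2}\|h\|_2\|\varphi\|_2+e^{-cn}(\|h\|_2+\|h\|_\infty)(\|\varphi\|_2+\|\varphi\|_\infty).$$
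*For a suitable $c>0$, uniformly for $1\le j\le\log n$,*
$$\big\|T_j(h)\cdot D(\varphi)-2\,\mathbf 1_{j=1}\langle h,\varphi\rangle\big\|_\mu\ll\eta+\|h\varphi\|_2,\qquad\big\|T_j(h)\cdot D^*(\varphi)\big\|_\mu\ll\eta.$$

*Proof.* In orthonormal coordinates,
$$|T\cdot D|^2=\sum_{a,a',J}T_{aJ}D_aT_{a'J}D_{a'}.$$
Apply (4) to each summand. There are $n^{O(\log n)}$ summands, so exponentially small errors remain exponentially small after summation.

For independent uniformly random rank-one projections $P,P'$,
$$\mathbb E\langle P,P'\rangle=1/n,\qquad\mathbb E\langle P,P'\rangle^2\le3/n^2.\tag{8}$$
The pairing $(T_{aJ}D_a)(T_{a'J}D_{a'})$ contributes $|m|^2$, where
$$m=2(1-1/n)\langle h,\varphi\rangle\,\mathbb E P^{\otimes(j-1)}.$$
Each other pairing contributes at most
$$4\|h\|_2^2\|\varphi\|_2^2\,\mathbb E(\langle P,P'\rangle-1/n)^2\ll n^{-2}\|h\|_2^2\|\varphi\|_2^2.$$
The first quartic integral contributes at most $8\|h\varphi\|_2^2$. The second is exponentially small by (6).

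By (3), the mean of $T\cdot D$ is $m$ up to an exponentially small error. Hence $\|T\cdot D-m\|_\mu\ll\eta+\|h\varphi\|_2$. For $j=1$, we have $m=2\langle h,\varphi\rangle+O(\eta)$. For $j\ge2$, we have $|\mathbb EP^{\otimes(j-1)}|^2=\mathbb E\langle P,P'\rangle^{j-1}\le1/n$, so $|m|\ll\eta$. This proves the first estimate.

For $D^*$, replace the coordinates of $\varphi P^\circ$ by their Fourier transforms. Both quartic integrals are exponentially small by (6). The two pairings joining $T$ to $D^*$ are exponentially small by (7). The remaining pairing is unchanged, by Plancherel. ∎

## 3. The kernels

For $|\delta|\le\frac12$, put $s=\frac n4+\frac{n\delta}2$ and $s'=\frac n2-s$. For $\delta>-\frac12$, put $\gamma_\delta=\Gamma(s)\Gamma(n/2+1)^{-1/2-\delta}$. Stirling's formula gives
$$\partial_\delta\log\gamma_\delta=\frac n2\Big(1+\log\big(\tfrac12+\delta\big)\Big)+O(\log n)\qquad(-\tfrac14\le\delta\le\tfrac12).\tag{9}$$

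Let $G_a$ be a Gamma variable of shape $a$, and put $Q(a,R)=\mathbb P(G_a>R)$. Chernoff's bound gives
$$1-Q(a,R)\le e^{-cn}\qquad(a\ge n/4,\ R\le0.21n).\tag{10}$$

For $0\le\delta\le\frac12$, define
$$h^+=\gamma_\delta^{-1}\int_1^\infty e^{-Ry}y^{s-1}dy=V^{-1/2-\delta}Q(s,R),\qquad h^-=\gamma_\delta^{-1}\int_1^\infty e^{-Ry}y^{s'-1}dy.$$
Then $0\le h^-\le h^+$. With $\Theta_L(y)=\sum_{x\in L}e^{-\pi y|x|^2}$, Riemann's formula in the critical strip reads
$$\pi^{-s}\Gamma(s)E(L,s)=\int_0^\infty\big(\Theta_L(y)-1-y^{-n/2}\big)y^{s-1}dy.$$
Splitting at $y=1$ and applying Poisson summation gives
$$F(L,\delta):=\omega_n^{-1/2-\delta}E(L,s)=S(h^+)+S^*(h^-)\qquad(0\le\delta<\tfrac12).\tag{11}$$

For the proof of Theorem 1, fix
$$\ell=\log n,\qquad v=\ell^{5/4},\qquad b=\ell^{2/3}/n,\qquad\lambda=\lambda(\delta)=(\delta+1/n)^{-1},$$
and define the middle and far regions
$$\mathcal M=\{v<V\le e^{n/5}\},\qquad\mathcal F=\{V>e^{n/5}\}.$$
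For $j\ge0$, put
$$g_j^+=\frac{v^\delta}{\gamma_\delta}\int_1^\infty\frac{(bRy)^j}{j!}e^{-Ry}y^{s-1}dy=\binom{s+j-1}jb^jv^\delta V^{-1/2-\delta}Q(s+j,R).\tag{12}$$
Define $g_j^-$ by the same integral with $y^{s'-1}$ in place of $y^{s-1}$. These kernels are nonnegative, $g_0^\pm=v^\delta h^\pm$, and
$$g_0^\pm\big(R(1+bz)\big)=\sum_{j\ge0}(-z)^jg_j^\pm(R)\qquad(|z|\le1).\tag{13}$$
The series of absolute values is at most $g_0^\pm(R(1-b))$. So (13) may be summed over a lattice and integrated term by term on $V>v$.

**Lemma 5.** *Let $M_0=1$ and $M_j=2^{-j}e^{2nb}$ for $j\ge1$. Uniformly for $0\le\delta\le\frac12$, $j\ge0$ and $i\in\{0,1\}$,*
$$\|\partial_\delta^ig_j^\pm\|_{L^2(\mathcal M)}\ll M_j\lambda^{1/2+i},\qquad\|\partial_\delta^ig_j^\pm\|_{L^\infty(\mathcal M)}\ll nM_j,\qquad\|\partial_\delta^ig_j^\pm\|_{L^2(\mathcal F)}\ll M_je^{-cn}.$$

*Proof.* For $0<a\le n/2$, we have $\binom{a+j-1}j(3b)^j\le(1-3b)^{-a}\le e^{2nb}$. Hence
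$$(j+1)\binom{a+j-1}jb^j\ll M_j.\tag{14}$$

*The kernel $g_j^+$ on $\mathcal M$.* Put $t=\log(V/v)\in(0,n/5]$. The logarithmic $\delta$-derivative of the binomial coefficient in (12) lies in $[0,2j]$. For $a\ge n/4$,
$$|\partial_aQ(a,R)|=|\operatorname{Cov}(\log G_a,\mathbf 1_{G_a>R})|\ll n^{-1/2}(1-Q(a,R))^{1/2}.$$
Thus $\partial_\delta Q(s+j,R)$ is always $O(\sqrt n)$. It is $O(1)$ when $t\le\sqrt n$, by (1) and (10). In either case it is $O(1+t)$, so
$$|\partial_\delta^ig_j^+|\ll M_j(1+t)^ie^{-\delta t}V^{-1/2}\ll M_j(1+t)^ie^{-t/\lambda}V^{-1/2}.$$
Since $V^{-1}dV=dt$ and $\lambda\ge1$, the first two bounds follow.

*The kernel $g_j^-$ on $\mathcal M$.* We have $y^{s'}\le y^{n/4}$, and (9) gives $v^\delta\gamma_0/\gamma_\delta\le e^{-n\delta/10}$. Differentiation in $\delta$ multiplies the integrand by $O(n(1+\log y))=O(ny)$. After extending the integral to $(0,\infty)$, the extra factor $y$ costs $(n/4+j)/R\ll j+1$. By (14),
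$$|\partial_\delta^ig_j^-|\ll M_jn^ie^{-n\delta/10}V^{-1/2}.$$
This suffices, because $n^{1/2+i}e^{-n\delta/10}\ll\lambda^{1/2+i}$.

*The region $\mathcal F$.* Put $\tilde\delta=\max(\delta,1/50)$ and $\tilde s=n/4+n\tilde\delta/2$. Using $(bRy)^j/j!\le2^{-j}e^{2bRy}$, we obtain
$$|\partial_\delta^ig_j^\pm|\ll\frac{nv2^{-j}}{\gamma_\delta}\int_0^\infty e^{-(1-2b)Ry}y^{\tilde s}dy\ll nv\,2^{-j}e^{2nb}\frac{\gamma_{\tilde\delta}}{\gamma_\delta}V^{-1/2-\tilde\delta}.$$
Since $\frac12(1+\log0.52)<0.18$, (9) gives $\gamma_{\tilde\delta}/\gamma_\delta\le e^{0.18n\tilde\delta}$. On the other hand, $\|V^{-1/2-\tilde\delta}\|_{L^2(\mathcal F)}\ll e^{-0.2n\tilde\delta}$. As $nve^{2nb}=e^{o(n)}$, the last bound follows. ∎

For integers $0\le k\le\log_2n$, let
$$I_k=\{\delta\in[0,\tfrac12]:2^k\le\lambda(\delta)<2^{k+1}\}.$$
These intervals cover $[0,\frac12]$, and $I_k$ has length at most $2^{-k}$.

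Suppose that $\Xi$ is a linear map from kernels on $V>v$ to random vectors, that it commutes with $\partial_\delta$, and that
$$\|\Xi(g)\|_\mu\ll\varepsilon\|g\|_{L^2(\mathcal M)}+e^{-cn}\|g\|_{L^\infty(\mathcal M)}+\|g\|_{L^2(\mathcal F)}.$$
Bound the supremum on $I_k$ by the value at one point plus the integral of the absolute derivative. Minkowski's inequality and Lemma 5 then give
$$\Big\|\sup_{\delta\in I_k}|\Xi(g_j^\pm)|\Big\|_\mu\ll(\varepsilon+e^{-cn})M_j2^{k/2}.\tag{15}$$
All lattice sums and integrals used below commute with $\partial_\delta$, because the kernels have Gaussian decay.

## 4. Proof of Theorem 1

Whenever we show that an event holds w.h.p., we impose it on both $L$ and $L^*$.

### Step 1. The deformation

Measure the initial fluctuation at scale $k$ by
$$Z_k=2^{-k/2}\sum_{L_0\in\{L,L^*\}}\sum_\pm\sup_{\delta\in I_k}\big|S_{L_0}(\mathbf 1_{V>v}g_0^\pm)\big|.$$
By (5) and (15), $\mathbb EZ_k^2\ll1$. Put
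$$\mathcal K=\{k:\ell\le2^k\le n/50\},\qquad\mathcal K_0=\mathcal K\cup\{0\},\qquad K=\ell^{1/10}.$$
There are $O(\ell)$ scales, of which $O(\log\ell)$ lie outside $\mathcal K$. By Markov's inequality, w.h.p.
$$\sum_kZ_k^2\le\ell^{6/5},\qquad Z_k\le K\quad(k\notin\mathcal K).\tag{16}$$

Define
$$\varphi_0=v^{-1/2}\mathbf 1_{V\le v},\qquad\varphi_k=2^{-k/2}V^{-1/2}\mathbf 1_{2^k<u\le2^{k+1}}\quad(k\in\mathcal K).$$
These functions have $L^2$ norm one and disjoint supports inside $V\le e^{n/25}$. For $k\in\mathcal K$, we have $\|\varphi_k\|_\infty\le n^{-1/2}$. In this section we use Lemma 4 with $\alpha_1=1/5$ and $\alpha_2=1/25$.

Put $D_k=D(\varphi_k)$, $D_k^*=D^*(\varphi_k)$, and
$$a_0=6\sqrt v\log v,\qquad a_k=600(Z_k+K)\quad(k\in\mathcal K).$$
The deformation is
$$A=\frac1n\sum_{k\in\mathcal K_0}a_k(D_k-D_k^*),\qquad L'=e^{A/2}L.$$
The matrix $A$ is symmetric and traceless. Replacing $L$ by $L^*$ fixes every $a_k$ and changes $A$ to $-A$. Hence
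$$(L')^*=(L^*)'.\tag{17}$$

Apply Lemma 4 with $j=1$, followed by Chebyshev's inequality. W.h.p., every entry of the Gram matrix of the $O(\ell)$ matrices $D_k,D_k^*$ is within $n^{-1/3}$ of the corresponding entry of $2I$, except that $|D_0|^2$ and $|D_0^*|^2$ are only known to be $2+o(1)$. In particular, this Gram matrix is at most $3I$. By (16),
$$\sum_{k\in\mathcal K_0}a_k^2\ll v\log^2v+\ell^{6/5}=o((nb)^2).$$
Therefore $|A|=o(b)$, which gives the bound claimed in the theorem.

Put $B=e^A-I$. Since $|B-A|\le|A|^2$,
$$\frac Bb=\sum_{k\in\mathcal K_0}\frac{a_k}{nb}(D_k-D_k^*)+C,\qquad|B|\le b,\quad|C|\le b,\quad0\le\frac{a_k}{nb}\le1.\tag{18}$$
The deformation replaces $R$ by $R(1+\langle B,P\rangle)$. Because $\det e^{A/2}=1$, we have $S_{L'}(g)=S_L(g\circ e^{A/2})$. We split this expression according to the volume $V(x)$ *before* deformation.

### Step 2. The region $V\le v$

By (5) and Siegel's formula, w.h.p. there are at most $2v$ nonzero lattice vectors in this region, and all of them have $V\ge1/v$.

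Let $M$ be any of the matrices $D_k$ with $k\in\mathcal K$, or $D_k^*$ with $k\in\mathcal K_0$. Then $|M|\le2$, and
$$\sum_{\substack{x\in L\setminus0\\V(x)\le v}}\langle P_x,M\rangle^2=\sqrt v\,\langle T_2(\varphi_0)\cdot M,M\rangle+\int_{V\le v}\langle P,M\rangle^2dx.$$
The integral is $O(v/n)$ by (8). Lemma 4 gives $\|T_2(\varphi_0)\cdot M\|_\mu\ll n^{-1/2}$. Hence, w.h.p., $|\langle P_x,M\rangle|\le n^{-1/6}$ for all these $x$ and $M$ simultaneously.

For $D_0$, use $\langle P_x,P_{x'}\rangle\ge0$ and keep the terms $x'=\pm x$. This gives $\langle P_x,D_0\rangle\ge v^{-1/2}(2-2v/n)$. It follows that
$$\tfrac n2\langle A,P_x\rangle\ge6\log v-o(1).$$
Jensen's inequality gives $\langle e^A,P_x\rangle\ge e^{\langle A,P_x\rangle}$. Thus $V(e^{A/2}x)\ge v^4$, and so $g_0^\pm(e^{A/2}x)\le v^{-2}$. These lattice vectors contribute at most $2/v$ in total.

Next consider the integral subtracted in $S$. By Jensen's inequality on the sphere, the average of $\langle e^A,P\rangle^{-s}$ is at least $(\operatorname{tr}e^A/n)^{-s}$. This is $1-o(1)$, because $\operatorname{tr}e^A\le n+|A|^2$. Using (10),
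$$\int_{V\le v}g_0^+(e^{A/2}x)\,dx\ge(1-o(1))\int_0^vV^{-1/2}dV=(2-o(1))\sqrt v.$$
The corresponding integral of $g_0^-$ is nonnegative. Therefore, for all $0\le\delta<\frac12$,
$$S\big(\mathbf 1_{V\le v}\,(g_0^+\circ e^{A/2})\big)\le-\tfrac32\sqrt v,\qquad S\big(\mathbf 1_{V\le v}\,(g_0^-\circ e^{A/2})\big)\le2/v.\tag{19}$$

### Step 3. The region $V>v$

Fix either sign and omit it from the notation. By (13),
$$S\big(\mathbf 1_{V>v}\,(g_0\circ e^{A/2})\big)=S(\mathbf 1_{V>v}g_0)+\sum_{j\ge1}(-1)^j\big\langle T_j(\mathbf 1_{V>v}g_j),(B/b)^{\otimes j}\big\rangle.$$
Split each term into its parts on $\mathcal M$ and $\mathcal F$. On $\mathcal M$, for $j\le\ell$, substitute (18) in the first tensor slot. Bound all other factors $B/b$ by $|B/b|\le1$. We obtain
$$S\big(\mathbf 1_{V>v}\,(g_0\circ e^{A/2})\big)\le S(\mathbf 1_{V>v}g_0)-\frac2{nb}\sum_{r\in\mathcal K}a_r\langle g_1,\varphi_r\rangle+\mathcal E(\delta),\tag{20}$$
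where, with $U_j=T_j(\mathbf 1_{\mathcal M}g_j)$,
$$\begin{aligned}\mathcal E(\delta)={}&\sum_{j\ge1}|T_j(\mathbf 1_{\mathcal F}g_j)|+\sum_{j>\ell}|U_j|+b\sum_{1\le j\le\ell}|U_j|\\&+\sum_{1\le j\le\ell}\sum_{r\in\mathcal K_0}\Big(\big|U_j\cdot D_r-2\,\mathbf 1_{j=1}\langle\mathbf 1_{\mathcal M}g_1,\varphi_r\rangle\big|+|U_j\cdot D_r^*|\Big).\end{aligned}$$
The random coefficients $a_r$ do not appear in $\mathcal E$, so their dependence on $L$ causes no difficulty.

Every expression inside an absolute value is linear in one kernel $g_j$. Estimate the first three sums by (5) and (15), and the last by Lemma 4 and (15). For the last sum, note that $\|h\varphi_r\|_2\le n^{-1/2}\|h\|_2$ whenever $h$ is supported in $\mathcal M$ and $r\in\mathcal K_0$. The result is
$$\Big\|\sup_{I_k}\mathcal E\Big\|_\mu\ll2^{k/2}e^{2nb}\big(e^{-cn}+2^{-\ell}+b+\ell n^{-1/2}\big)=2^{k/2}n^{-1/2+o(1)}.$$
Hence, w.h.p., for every $k$ and both signs,
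$$\sup_{I_k}\mathcal E\le\tfrac12\,2^{k/2}.\tag{21}$$

### Step 4. Positivity of the generator

Every inner product $\langle g_1^\pm,\varphi_r\rangle$ in (20) is nonnegative, for every $\delta$. Thus the correction made at one scale cannot harm another.

Suppose that $r\in\mathcal K$ and $2^r\le\lambda(\delta)$. Then $\delta u\le2$ on the support of $\varphi_r$. Also $R\le0.21n$ there, by (1). Hence (10) and (12) give
$$\frac2{nb}\langle g_1^+,\varphi_r\rangle\ge\frac{2s}n\,2^{-r/2}\int_{2^r}^{2^{r+1}}e^{-\delta u}Q(s+1,R)\,du\ge\frac{2^{r/2}}{4e^2}\ge\frac{2^{r/2}}{30}.$$

By (11) and (17), $v^\delta F(L',\delta)=S_{L'}(g_0^+)+S_{(L^*)'}(g_0^-)$. Apply (19)–(21) to $L$ with the plus sign and to $L^*$ with the minus sign. For $\delta\in I_k$ with $\delta<\frac12$, this gives
$$v^\delta F(L',\delta)\le-\sqrt v-20\sum_{\substack{r\in\mathcal K\\r\le k}}(Z_r+K)2^{r/2}+(Z_k+1)2^{k/2}.$$
The right side is negative in each of the three possible cases.

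- If $2^k<\ell$, then (16) bounds the last term by $2\ell^{3/5}$, which is less than $\ell^{5/8}=\sqrt v$.
- If $k\in\mathcal K$, the term $r=k$ exceeds the last term.
- If $2^k>n/50$, take $r=\max\mathcal K$. Then $2^r>n/100\ge2^k/100$, so this term is at least $2K2^{k/2}\ge(Z_k+1)2^{k/2}$.

Thus $E(L',s)<0$ for $n/4\le s<n/2$. The same holds for $(L^*)'=(L')^*$, and the functional equation then gives $E(L',s)<0$ for $0<s\le n/4$. ∎

## 5. Proof of Theorem 2

We must show that $F(L,\delta)/\sigma\to N(0,1)$. Note that $\sigma\to\infty$. By (9), $\gamma_{-\delta}/\gamma_\delta=e^{-\delta U}$ for some $U=(\kappa+o(1))n$. Thus
$$h^-=V^{-1/2}e^{-\delta(U-u)}Q(s',R).$$

### Step 1. Truncation

Fix $0<\varepsilon<\kappa/4$ and put $\alpha=\kappa/2-\varepsilon$. Choose a smooth function $\chi$ with values in $[0,1]$, supported in $[0,\alpha n]$ and equal to $1$ on $[1,\alpha n-1]$, with $\chi',\chi''=O(1)$. Put
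$$f^+=\chi(u)V^{-1/2}e^{-\delta u},\qquad f^-=\chi(u)V^{-1/2}e^{-\delta(U-u)},$$
$$Y=S(f^+)+S^*(f^-),\qquad\tau^2=2\|f^+\|_2^2+2\|f^-\|_2^2.$$

Up to $O(1)$, the number $\tau^2/2$ is the integral of $e^{-2\delta u}$ over $[0,\alpha n]\cup[U-\alpha n,U]$. This integrand is nonincreasing. So its integral over any interval of length $tn$ in $[\kappa n/4,\infty)$ is $O(t\sigma^2)$. Therefore
$$\tau^2/\sigma^2=1+O(\varepsilon)+o(1).\tag{22}$$

We estimate $h^\pm-f^\pm$ in four ranges, using $h^-\le h^+$. By (1), $u=\kappa n/2$ corresponds to $R\sim n/4$, while $s,s'\sim n/4$.

- On $u\le1$, the $L^1$ norm is $O(1)$.
- On $1<u\le\alpha n-1$, Chebyshev's inequality shows that $Q(s,R)$ and $Q(s',R)$ are $1-o(1)$ uniformly. The $L^2$ norm is $o(\sigma)$.
- On $\alpha n-1<u\le(\kappa/2+\varepsilon)n$, the squared $L^2$ norm is $O(\varepsilon\sigma^2+1)$.
- On $u>(\kappa/2+\varepsilon)n$, Chebyshev's inequality gives $Q(s,R)\ll_\varepsilon n/R^2\ll n^{-1}e^{-4u/n}$. The $L^2$ norm is $o(1)$.

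Siegel's formula in the first range and (5) in the others give
$$\mathbb E|F(L,\delta)-Y|\le\big(O(\sqrt\varepsilon)+o(1)\big)\sigma.\tag{23}$$
By (22) and (23), it suffices to prove that $Y/\tau\to N(0,1)$ for each fixed $\varepsilon$.

### Step 2. The Laplacian and the gradient

For a traceless symmetric matrix $A$, put $\partial_AY(L)=\frac d{dt}Y(e^{tA/2}L)|_{t=0}$. Summing over an orthonormal basis of such matrices, define $\nabla Y=\sum(\partial_AY)A$ and $\Delta Y=\sum\partial_A^2Y$. We have
$$\sum_A\langle A,P\rangle^2=1-\tfrac1n,\qquad\sum_AA^2=(1-\tfrac1n)(\tfrac n2+1)I.$$
For $f=f^\pm$, with primes denoting derivatives in $R$, it follows that
$$\nabla S(f)=D(Rf'),\qquad\nabla S^*(f)=-D^*(Rf'),$$
$$\Delta S(f)=(1-\tfrac1n)\,S\big(R^2f''+(\tfrac n2+1)Rf'\big).$$
The last formula also holds with $S^*$ in place of $S$.

Now $R\,\partial_R=\frac n2\partial_u$ and $\delta\to0$. The terms containing $\chi'$ or $\chi''$ have $L^2$ norm $O(1)=o(\tau)$ before the powers of $n$ are included. Hence
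$$\|Rf'+\tfrac n4f\|_2=o(n\tau),\qquad\|R^2f''-\tfrac{n^2}{16}f\|_2=o(n^2\tau).$$
By (5),
$$\big\|\Delta Y+\tfrac{n^2}{16}Y\big\|_\mu=o(n^2\tau),\qquad\big\|\nabla Y+\tfrac n4\big(D(f^+)-D^*(f^-)\big)\big\|_\mu=o(n\tau).\tag{24}$$

Apply Lemma 4 with $j=1$ and $\alpha_1=\alpha_2=\alpha$. This is allowed because $2\alpha<\kappa<2/5$. Since $0\le f^\pm\le V^{-1/2}\mathbf 1_{V\ge1}$, we have $\|(f^\pm)^2\|_2\le1$. The lemma gives $|D(f^+)-D^*(f^-)|^2=\tau^2+o(\tau^2)$ in $L^2(\mu)$. Together with (24), this yields
$$\mathbb E\Big||\nabla Y|^2-\tfrac{n^2}{16}\tau^2\Big|=o(n^2\tau^2).\tag{25}$$

### Step 3. Integration by parts

By (5), the function $e^{itY/\tau}\partial_AY$ and its $\partial_A$-derivative are integrable. Since $\mu$ is invariant, that derivative has mean zero. Summing over $A$ gives
$$\mathbb E\big[e^{itY/\tau}\Delta Y\big]+\frac{it}\tau\,\mathbb E\big[e^{itY/\tau}|\nabla Y|^2\big]=0.$$
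Let $\phi(t)=\mathbb Ee^{itY/\tau}$. By (24) and (25), $\phi'(t)=-t\phi(t)+o(1)$, uniformly for bounded $t$. Since $\phi(0)=1$, we conclude that $\phi(t)\to e^{-t^2/2}$. Thus $Y/\tau\to N(0,1)$, and letting $\varepsilon\to0$ in (22) and (23) completes the proof. ∎
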